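\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem_empty}{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Obig}{{\mathcal O}}
\newcommand{\Bcal}{{\mathcal B}}
\newcommand{\Gcal}{{\mathcal G}}
\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\id}{{\rm id}}

\title{Herman's Theory in the Whole Range\\ of Finite Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
For all $\delta\ge0$ and $r>2+\delta$, we show that the conjugacy between a $C^r$ circle diffeomorphism with
rotation number in $D_\delta$ and the rotation has $r-1-\delta$ derivatives, in Zygmund's sense if this number is
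an integer. We also find all rotation numbers for which every diffeomorphism of H\"older--Zygmund class $r>2$ is
$C^1$-linearizable. This condition is strictly stronger than the one that governs diffeomorphisms close to a
rotation.
\end{abstract}

\section{Introduction}

For $\delta\ge0$, let $D_\delta$ be the set of irrational $\rho$ with
$\inf_{p/q}q^{2+\delta}|\rho-p/q|>0$. In terms of the convergents $p_n/q_n$ of $\rho$, this says that
$q_{n+1}/q_n^{1+\delta}$ is bounded. The following theorem combines the results of~\cite{KT} and~\cite{T}.

\begin{theorem_empty}[Khanin--Teplinsky, Teplinsky]
Suppose that $0\le\delta<1$ and $2+\delta<r<3+\delta$. Then the conjugacy of any $C^r$ circle diffeomorphism with
rotation number in $D_\delta$ is of class $C^{r-1-\delta}$.
\end{theorem_empty}

Here and below, circle diffeomorphisms preserve orientation. The {\em conjugacy} of a diffeomorphism $T$ with
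irrational rotation number $\rho\in(0,1)$ is the homeomorphism $\phi$ given by Denjoy's theorem:
$\phi\circ T=R_\rho\circ\phi$, where $R_\rho(x)=x+\rho$. It is unique up to a rotation. If $\phi\in C^1$, then
$\phi'>0$ by minimality, so $\phi^{-1}$ is as smooth as $\phi$.

Whether the range of parameters can be enlarged is left open in~\cite{T}. We remove both restrictions $\delta<1$
and $r<3+\delta$. Let $\Lambda^a$ be the H\"older--Zygmund class. It equals $C^a$ for non-integer $a$, while
$C^a\subset\Lambda^a\subset C^{a-\eps}$ for integer $a$.

\begin{theorem}\label{th:main}
Suppose that $\delta\ge0$ and $r>2+\delta$. Then the conjugacy of any $\Lambda^r$ circle diffeomorphism with
rotation number in $D_\delta$ is of class $\Lambda^{r-1-\delta}$. In particular, $T\in C^r$ implies
$\phi\in C^{r-1-\delta}$ whenever $r-1-\delta$ is not an integer.
\end{theorem}

This is the best possible for each individual rotation number, and the Zygmund class cannot be avoided.

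\begin{theorem}\label{th:sharp}
Let $r>2$, $1<s\le r$, let $\rho$ be irrational, and put $L=\limsup q_{n+1}/q_n^{r-s}$.

{\rm(a)} If $L=\infty$, there is a $C^r$ diffeomorphism with rotation number $\rho$ whose conjugacy is not in
$\Lambda^s$.

{\rm(b)} If $L>0$ and $s$ is an integer, there is a $\Lambda^r$ diffeomorphism with rotation number $\rho$ whose
conjugacy is not in $C^s$.
\end{theorem}

For instance, at the endpoint $r=3+\delta$, $0<\delta<1$, of the theorem in~\cite{T} the conjugacy need not be
$C^2$.

Theorems~\ref{th:main} and~\ref{th:sharp} say exactly which rotation numbers force the conjugacy to have $s>1$
derivatives. For $s=1$ the answer is not a Diophantine condition. Let $\alpha_0=\rho$ and
$\alpha_{n+1}=\{1/\alpha_n\}$. We write $\rho\in\Bcal_r$ if
$$
\sum_{n\ge0}\frac{q_{n+1}}{q_n^{r-1}}<\infty .
$$
We write $\rho\in\Hcal_r$ if, for every $\mu_0\in(0,1)$,
\begin{equation}\label{eq:H}
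\sum_{n\ge0}\frac{\mu_n}{\alpha_n}<\infty,\qquad\text{where}\quad
\mu_{n+1}=\mu_n\max\{\alpha_n,\mu_n\}^{r-2}.
\end{equation}

\begin{theorem}\label{th:C1}
Let $r>2$ and let $\rho$ be irrational.

{\rm(a)} All $\Lambda^r$ diffeomorphisms with rotation number $\rho$ have $C^1$ conjugacies if and only if
$\rho\in\Hcal_r$.

{\rm(b)} All $\Lambda^r$ diffeomorphisms with rotation number $\rho$ in some $\Lambda^r$-neighbourhood of $R_\rho$
have $C^1$ conjugacies if and only if $\rho\in\Bcal_r$.
\end{theorem}

We will see that $\bigcup_{\delta<r-2}D_\delta\subset\Hcal_r\subsetneq\Bcal_r$, so the local and the global
problems have different answers. When $r$ is an integer, the conditions of Theorem~\ref{th:C1} remain sufficient
for the smaller class $C^r$, but we do not claim that they are necessary for it.

The global theory goes back to Herman~\cite{H}, and to Yoccoz~\cite{Y} for general Diophantine numbers; Sinai and
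Khanin~\cite{SK} gave another approach. Outside the range of~\cite{KT,T}, the best general result known to us is
that of Katznelson and Ornstein~\cite{KO}: for $r>2+\delta$ the conjugacy is $C^{r-1-\delta-\eps}$ for every
$\eps>0$. Their examples show that the exponent $r-1-\delta$ cannot be raised, and Theorem~\ref{th:sharp} is an
elementary refinement of that fact. Sufficient conditions for $C^1$ conjugacy of $C^2$ maps are given by Tong, Xiao
and Li~\cite{TXL}, and sharp thresholds at $r=2$, $\delta=0$ by Li and Wang~\cite{LW}. Theorem~\ref{th:C1} is a
finitely smooth counterpart of Yoccoz's theorems~\cite{Y2} on analytic diffeomorphisms, where the local condition
is Brjuno's and the global one is the stronger condition $\Hcal$.

Our plan is borrowed from~\cite{Y2}: we renormalize until a local theorem applies, and we build counterexamples by
running the renormalization backwards. The process is started by a cross-ratio argument in the spirit
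of~\cite{SK,KT}. The local theorem is proved by the classical method of Moser~\cite{M}, with R\"ussmann's
estimate~\cite{R} of the small divisors. The main new points are two estimates of the rate at which the
renormalizations approach rotations in the top norm, Lemmas~\ref{lem:small} and~\ref{lem:run}. In the second of
them the leading constant is exactly $1$ and the first-order correction vanishes; this is what makes the condition
$\Hcal_r$ exact. No earlier theorem on the smoothness of the conjugacy is used.

Throughout, $r>2$ is fixed, and
$$
\tau=r-2,\qquad m=\lceil r\rceil+1,\qquad \kappa=\frac1{8r}.
$$
Unless stated otherwise, the constants in $\Obig(\cdot)$ and the meaning of ``small enough'' depend only on the
smoothness exponents and on the $\Obig$-constants in the hypotheses. We write $A\sim B$ if $A=\Obig(B)$ and
$B=\Obig(A)$.

\section{Distortion tools}

Let $\nabla_tu(x)=\sum_{i=0}^m(-1)^{m-i}\binom mi u(x+it)$ be the $m$th difference. For $0<a\le r$ and a segment
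$J$, or $J=\R$, put
$$
[u]_{a,J}=\sup_{x,\,x+mt\in J}\frac{|\nabla_tu(x)|}{|t|^a},\qquad \|u\|_{a,J}=\|u\|_{0,J}+[u]_{a,J},
$$
where $\|\cdot\|_0$ is the supremum norm. This is the norm of $\Lambda^a$. We omit $J$ when it is $\R$ or is clear.
The seminorm vanishes on polynomials of degree less than $m$. Conjugating a map $F$ by $x\mapsto Nx$, which we call
{\em magnifying} it $N$ times, multiplies $[F]_r$ by $N^{1-r}$.

We use the following standard facts, on $\R$ and on segments of length $\sim1$; see~\cite{DL,BL}.

\begin{itemize}
\item[(Z1)] $\|u\|_a\sim\|u\|_0+\|u'\|_{a-1}$ for $a>1$. For $a'<a$ the space $\Lambda^a$ embeds in $C^{a'}$, and
on a segment the embedding is compact.

\item[(Z2)] $\Lambda^a$ is an algebra. If $a>1$ and $\|K'\|_{a-1}=\Obig(1)$, then
$\|u\circ K\|_a=\Obig(\|u\|_a)$. Consequently $\|u\circ(K+v)-u\circ K\|_a=\Obig(\|u'\|_a\|v\|_a)$ when
$\|v\|_a=\Obig(1)$. If also $K'\sim1$, then $\|(K^{-1})'\|_{a-1}=\Obig(1)$.

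\item[(Z3)] (Whitney's inequality.) On a segment, $\|u-P\|_a=\Obig([u]_a)$ for some polynomial $P$ of degree less
than $m$.
\end{itemize}

Let $u$ have period $1$ and mean $\bar u$. Then $[u]_r$ can be computed using $x\in[0,1]$ and $|t|\le\frac12$ only.
Moreover, $\int_{-1/2}^{1/2}\nabla_tu(x)\,dt=\pm(u(x)-\bar u)$, so
\begin{equation}\label{eq:periodic}
\|u\|_r\le3[u]_r\quad\text{if $u$ has period $1$ and vanishes somewhere.}
\end{equation}

For smooth functions and $N\ge1$ we put $|u|_N=\max_{0\le k\le m}N^{-k}\|u^{(k)}\|_0$. If $|\log H'|_N$ and
$|\log K'|_N$ are $\Obig(1)$, the same is true for $H^{-1}$ and $H\circ K$, and
\begin{equation}\label{eq:scale}
|u\circ H|_N=\Obig(|u|_N),\qquad |H\circ(K+u)-H\circ K|_N=\Obig(|u|_N),
\end{equation}
the latter provided $N|u|_N=\Obig(1)$. Magnification reduces these statements to $N=1$, where they follow from the
chain rule. If $|\log h'|_{N'}=\Obig(1)$ and $N'/N$ is large enough, then
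\begin{equation}\label{eq:add}
|\log(H\circ h)'|_{N'}\le|\log H'|_N+|\log h'|_{N'},
\end{equation}
because $(N')^{-k}\|(u\circ h)^{(k)}\|_0=\Obig(|u|_NN/N')$ for $1\le k\le m$. Finally,
$|\nabla_tu|=\Obig(\min\{1,N|t|\}^m|u|_N)$. Summing two geometric series, we see that for $N_{i+1}\ge2N_i$
\begin{equation}\label{eq:lacunary}
|u_i|_{N_i}\le AN_i^{-a}\ \text{ for all }i\quad\Longrightarrow\quad\Bigl\|\sum u_i\Bigr\|_a=\Obig(A).
\end{equation}

The first lemma is a chain rule that keeps track of the leading constant.

\begin{lemma}\label{lem:chain}
Let $u\in\Lambda^r$, $\Phi=\Phi_0+\Phi_1$ and $K=K_0+K_1$, where $|\Phi_0|_1+|K_0'|_1=\Obig(1)$ and
$\|\Phi_1\|_r+\|K_1\|_r\le\xi=\Obig(1)$. Then for $t=\Obig(1)$
$$
\nabla_t(\Phi\cdot u\circ K)(x)=\Phi(x)\,(\nabla_{tK'(x)}u)(K(x))+\Obig\bigl(\|u\|_r|t|^r(\xi+|t|^{1/2})\bigr).
$$
The same holds for functions defined on segments of length $\sim1$ containing all the points involved.
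\end{lemma}

\begin{proof}
Let $\|u\|_r=1$. Write $u=P+E$, where $P$ is the Taylor polynomial of degree $\lceil r\rceil-1$ at $K(x)$. Near
$x$, the function $\Phi\cdot P\circ K$ differs by $\Obig(\xi)$ in $\Lambda^r$ from $\Phi_0\cdot P\circ K_0$, which
is bounded in $C^m$. Its $m$th difference is therefore $\Obig(\xi|t|^r+|t|^m)$.

At distance $\Obig(t)$ from $K(x)$ we have $E=\Obig(|t|^{r-1/2})$ and $E'=\Obig(|t|^{r-3/2})$. Also
$\Phi(x+it)=\Phi(x)+\Obig(t)$ and $K(x+it)=K(x)+itK'(x)+\Obig(t^2)$. Hence
$$
\nabla_t(\Phi\cdot E\circ K)(x)=\Phi(x)(\nabla_{tK'(x)}E)(K(x))+\Obig(|t|^{r+1/2}).
$$
The $m$th differences of $E$ and $u$ coincide, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:dist}
Let $F$ be an increasing diffeomorphism of $\R$ with $\|\log F'\|_{r-1}\le A$. Suppose that the images $J_i=F^iJ$
of a segment satisfy $\max_{i<j}|J_i|=\Obig(1)$ and $A\sum_{i<j}|J_i|=\Obig(1)$. Let $\psi_i$ be the map
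$F^i:J\to J_i$ in increasing affine coordinates that turn both segments into $[0,1]$. Then
$\|\log\psi_i'\|_{r-1}=\Obig(1)$ for all $i\le j$.
\end{lemma}

\begin{proof}
Let $x_l$ be the left end of $J_l$, and put $u_l(z)=\log F'(x_l+|J_l|z)-\log F'(x_l)$. Since $r-1>1$, we have
$\|u_l\|_{r-1}=\Obig(A|J_l|)$ on $[0,1]$. By the chain rule,
\begin{equation}\label{eq:sum}
\log\psi_i'={\rm const}+\sum_{l<i}u_l\circ\psi_l .
\end{equation}
As $\psi_i'=1$ somewhere, this gives $\psi_i'\sim1$, and after differentiation $\psi_i''=\Obig(1)$. If all $\psi_l$
are bounded in $\Lambda^a$, where $1<a\le r-1$, then by (\ref{eq:sum}) and (Z2) so are all $\log\psi_i'$, and the
$\psi_i$ are bounded in $\Lambda^{a+1}$. Starting from $a=\min\{2,r-1\}$ we reach $a=r-1$ in finitely many steps.
\end{proof}

The next lemma turns a commuting pair into a circle map. Put $J_*=[-4m,4m]$.

\begin{lemma}\label{lem:glue}
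Let $f,g$ be commuting increasing diffeomorphisms of $\R$, locally of class $\Lambda^r$, with $f<\id<g<f^{-1}$.
Suppose that $[g]_{r,J_*}\le\eps\le1$ and $\|f-R_{-1}\|_{r,J_*}\le\xi$, where $\xi$ is small enough. Then there is
an increasing diffeomorphism $\Psi$ of $\R$, locally of class $\Lambda^r$, such that $\Psi f\Psi^{-1}=R_{-1}$ and
$$
[\Psi g\Psi^{-1}]_r\le\eps\bigl(1+\Obig(\xi^{2\kappa})\bigr)+\Obig(\xi).
$$
\end{lemma}

\begin{proof}
Fix a smooth $\chi$ equal to $1$ on $(-\infty,-\frac23]$ and to $0$ on $[-\frac13,\infty)$. Put
$\Psi=\id+\chi\cdot(f^{-1}-R_1)$ on a neighbourhood of $[f(0),0]$. Then $\Psi\circ f=\Psi-1$ near $0$, and this
relation extends $\Psi$ to a diffeomorphism of $\R$. By (Z2), $\Psi^{\pm1}-\id=\Obig(\xi)$ in $\Lambda^r$ on
$[-3m,3m]$.

By (Z3), $g=P+E$ on $J_*$, where $\deg P<m$, $[E]_r\le\eps$ and $\|E\|_r=\Obig(\eps)$. The coefficients of $P$ are
bounded, since $\id<g<f^{-1}$. Thus on $[-m,m]$
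$$
\Psi g\Psi^{-1}=P+E\circ\Psi^{-1}+(P\circ\Psi^{-1}-P)+(\Psi-\id)\circ g\circ\Psi^{-1},
$$
and the last two terms are $\Obig(\xi)$ in $\Lambda^r$. The function $\Psi g\Psi^{-1}-\id$ has period $1$. So it
remains to show that
$$
|\nabla_t(E\circ\Psi^{-1})(x)|\le\eps\bigl(1+\Obig(\xi^{2\kappa})\bigr)|t|^r,\qquad x\in[0,1],\quad|t|\le\tfrac12 .
$$
For $|t|\le\xi^{4\kappa}$ this follows from Lemma~\ref{lem:chain}. For larger $|t|$ it follows from
$E\circ\Psi^{-1}-E=\Obig(\eps\xi)$, since then $\xi\le\xi^{1/2}|t|^r$.
\end{proof}

\section{Circle diffeomorphisms}

\subsection{Preparations}

We identify a circle diffeomorphism $T$ with its lift to $\R$ whose rotation number $\rho$ lies in $(0,1)$. Recall
that $T-R_\rho$ vanishes somewhere. Let $k_n$ be the partial quotients of $\rho$, and put $p_{-1}=q_0=1$,
$q_{-1}=p_0=0$. The numbers
$$
\Delta_n=(-1)^n(q_n\rho-p_n)=\alpha_0\alpha_1\cdots\alpha_n,\qquad\Delta_{-1}=1,
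$$
satisfy $\frac12\le q_n\Delta_{n-1}\le1$ and $\Delta_{n+2}\le\frac12\Delta_n$. For $0<j<q_{n+1}$ we have
${\rm dist}(j\rho,\Z)\ge\Delta_n$. Put
$$
\beta_n=\frac{\Delta_{n-1}^\tau}{\alpha_n}\sim\frac{q_{n+1}}{q_n^{r-1}},\qquad
B_k(\rho)=\sum_{0\le n<k}\beta_n,\quad 1\le k\le\infty .
$$
Then $B_k\ge\beta_0>1$, and $\rho\in\Bcal_r$ means $B_\infty(\rho)<\infty$. If $\rho$ is replaced by $\alpha_n$,
then $\Delta_{j-1}$ is replaced by $\Delta_{n+j-1}/\Delta_{n-1}$ and $\beta_j$ by $\beta_{n+j}/\Delta_{n-1}^\tau$.

Let $T_n=T^{q_n}-p_n$, so that $T_{-1}=R_{-1}$, $T_0=T$ and $T_{n+1}=T_n^{k_{n+1}}\circ T_{n-1}$. The {\em
fundamental segment} $\Delta^{(n)}(x)$ has endpoints $x$ and $T_n(x)$. The segments $T^i\Delta^{(n-1)}(x)$,
$0\le i<q_n$, together with $T^i\Delta^{(n)}(x)$, $0\le i<q_{n-1}$, form a partition of the circle. In any
coordinate on $\R$ with orientation $(-1)^n$, the commuting maps $f=T_{n-1}$ and $g=T_n$ satisfy
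$f<\id<g<f^{-1}$.

Let $T\in\Lambda^r$ and $\eps>0$. A circle diffeomorphism $F$ is an {\em $\eps$-model of level $n$} for $T$ if
$[F]_r\le\eps$ and there is a diffeomorphism $\Psi$ of $\R$, locally of class $\Lambda^r$, with
$$
\Psi T_{n-1}\Psi^{-1}=R_{-1},\qquad\Psi T_n\Psi^{-1}=F .
$$
The rotation number of $F$ is $\alpha_n$, and its conjugacy is $(-1)^n\Delta_{n-1}^{-1}\,\phi\circ\Psi^{-1}$. Hence
$\phi$ is of class $C^1$, or of class $\Lambda^s$ with $1<s\le r$, as soon as the conjugacy of some model is. By
(\ref{eq:periodic}), $\|F-R_{\alpha_n}\|_r\le3\eps$. A model of level $k$ for $F$ is a model of level $n+k$ for
$T$.

\subsection{Statements that use the smoothness of $T$}

In this subsection all diffeomorphisms are of class $\Lambda^r$ and have irrational rotation numbers. We first
prove, in the norm we need, the familiar fact that renormalizations converge to rotations. The use of a shortest
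fundamental segment comes from~\cite{Y}.

\begin{lemma}\label{lem:start}
For every $\eps>0$, the diffeomorphism $T$ has $\eps$-models of all sufficiently high levels.
\end{lemma}

\begin{proof}
In this proof constants may depend on $T$, and $n\to\infty$. Let $|T_{n-1}-\id|$ attain its minimum $\ell$ at
$x_0$. Put $x(z)=x_0+(-1)^n\ell z$, and let $f,g$ be the maps $T_{n-1},T_n$ in the coordinate $z$. Then $f(0)=-1$
and $f'(0)=1$. For $0\le i\le q_n$ put
$$
x_i=T^ix_0,\qquad\ell_i=T^ix(1)-x_i,\qquad\psi_i(z)=\frac{T^ix(z)-x_i}{\ell_i}.
$$
Fix an integer $L\ge1$. By the choice of $x_0$, the segment $J=x([-L,L])$ is covered by $2L$ fundamental segments
$\Delta^{(n-1)}(\cdot)$. Hence $\sum_{i<q_n}|T^iJ|\le2L$, and $\max_i|T^iJ|\to0$ by Denjoy's theorem. By
Lemma~\ref{lem:dist}, the functions $\log\psi_i'$ are bounded in $\Lambda^{r-1}$ on $[-L,L]$, uniformly in $n$ and
$i$.

Consider the degenerate cross-ratio distortion
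$$
\frac{T'(x)T'(y)(x-y)^2}{(T(x)-T(y))^2}.
$$
It is multiplicative under composition, and its logarithm is $o(|x-y|)$ uniformly, because $T\in C^2$. So the
corresponding quantity for $\psi_i$ tends to $1$ on bounded sets. Every $C^2_{\rm loc}$ limit of the maps $\psi_i$
is therefore a M\"obius map. It has no pole in $\R$ and fixes $0$ and $1$, so it is the identity. By compactness,
$\psi_i\to\id$ in $\Lambda^{r-1}$ on bounded segments, uniformly in $i\le q_n$.

Now use (\ref{eq:sum}) with $u_l(z)=\log T'(x_l+\ell_lz)-\log T'(x_l)$. On bounded segments, $u_l$ is a linear
function of slope $\Obig(\ell_l)$ plus a function which is $o(\ell_l)$ in $\Lambda^{r-1}$. Since
$\sum|\ell_l|=\Obig(1)$, we get $[\log\psi_i']_{r-1}\to0$. Thus $\psi_i\to\id$ in $\Lambda^r$ on $J_*$.

The maps $f$ and $g$ are affine functions of $\psi_{q_{n-1}}$ and $\psi_{q_n}$. From $f(0)=-1$ and $f'(0)=1$ we
obtain $\|f-R_{-1}\|_{r,J_*}\to0$. From $g(1)-g(0)\le f^{-1}(1)=\Obig(1)$ we obtain $[g]_{r,J_*}\to0$. It remains
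to apply Lemma~\ref{lem:glue}.
\end{proof}

The next lemma treats one step of renormalization when the rotation number is at most of the order of the
nonlinearity. It may be arbitrarily small.

\begin{lemma}\label{lem:small}
If $\|F-\id\|_r\le\eps$ and $\eps$ is small enough, then $F$ has an $\Obig(\eps^{1+\tau})$-model of level $1$.
\end{lemma}

\begin{proof}
Let $v=F-\id>0$ and $\ell=v(0)/\eps\le1$. Let $f$ and $g$ be the maps $F$ and $F^{q_1}-1$ in the coordinate
$z=x/\ell$. Then $f=\id+\eps X$, where $X(z)=v(\ell z)/v(0)$. We have $X(0)=1$ and $X'(z)=v'(\ell z)/\eps$, so
$\|X'\|_{r-1}=\Obig(1)$. Hence $\frac12\le X\le2$ on a fixed segment $[-2c,2c]$.

It follows that $J=[-c\ell,c\ell]$ is covered by $\Obig(1/\eps)$ segments of the form $[x,F(x)]$. Every segment of
this form has length at most $\eps$, and its images under $F^i$, $0\le i<q_1$, have total length at most $1$. So
Lemma~\ref{lem:dist} applies with $A=\Obig(\eps)$ and $j=q_1$. Since $f^{-1}<g<\id$, we conclude that $g$ is
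$\Obig(\eps)$-close to the identity in $C^0$ and bounded in $\Lambda^r$ on $[-c,c]$.

We now straighten $f$. Let $k=\lceil r\rceil-1$, so that $r-1\le k<r$. For a polynomial $U$ of degree at most $k$
with $U(0)=0$, consider the $(k-1)$-jet at $0$ of
$$
\frac{U\circ f-U}{\eps}=X\int_0^1U'(\id+s\eps X)\,ds .
$$
This defines a linear map between $k$-dimensional spaces. It is $\Obig(\eps)$-close to the map sending $U'$ to the
jet of $XU'$, which is triangular, with bounded entries and unit diagonal. So there is a polynomial $U$ with
bounded coefficients such that $U'(0)=1+\Obig(\eps)$ and
$$
U(f(z))-U(z)=\eps\bigl(1+\Obig(|z|^k)\bigr),\qquad|z|\le c .
$$
Change $U$ outside a fixed neighbourhood of $0$ so that it becomes a smooth diffeomorphism of $\R$.

The maps $UfU^{-1}$ and $UgU^{-1}$ are bounded in $\Lambda^r$ on a fixed neighbourhood of $0$, and
$UfU^{-1}(z)=z+\eps+\Obig(\eps^r)$ for $|z|\le4m\eps$. Magnify them $1/\eps$ times and reverse the orientation. On
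$J_*$ the first map becomes $R_{-1}+\Obig(\eps^{r-1})$ in $\Lambda^r$, and the second has seminorm
$\Obig(\eps^{r-1})$. Lemma~\ref{lem:glue} completes the proof.
\end{proof}

We turn to the opposite situation, in which the nonlinearity is small compared with the rotation numbers of $k$
consecutive levels. In Lemmas~\ref{lem:KAM} and~\ref{lem:run} we assume that
\begin{equation}\label{eq:theta}
[F]_r\le\eps,\qquad\theta:=\eps B_k(\alpha)\le c_0 .
\end{equation}
Here $\alpha$ is the rotation number of $F$, the symbols $q_i,\Delta_i,\alpha_i,\beta_i$ refer to $\alpha$, and
$c_0=c_0(r)\in(0,1)$ is small enough. Note that $\eps\le\theta$.

Fix an even Schwartz kernel whose Fourier transform equals $1$ near $0$ and is supported in $(-1,1)$. Let $S_N$ be
the convolution with this kernel at scale $1/N$. For $u$ of period $1$, $S_Nu$ is a trigonometric polynomial of
degree less than $N$. The operators $S_N$ are uniformly bounded in $C^0$ and $\Lambda^r$, and they obey the usual
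estimates
\begin{equation}\label{eq:smoothing}
\begin{gathered}
\|u-S_Nu\|_0+N^{-m}\|(S_Nu)^{(m)}\|_0=\Obig(N^{-r}\|u\|_r),\\
|u-S_Nu|_N=\Obig(N^{-m}\|u^{(m)}\|_0).
\end{gathered}
\end{equation}
For an integer $M\ge2$ put $N_\nu=M^\nu$ and $F^{(\nu)}=R_\alpha+S_{N_\nu}(F-R_\alpha)$. For $\nu\ge1$ put
$$
\Omega_\nu=\min_{0<j<N_\nu}{\rm dist}(j\alpha,\Z),\qquad\theta_\nu=\eps N_\nu^{1-r}/\Omega_\nu .
$$
If $q_i<N_\nu\le q_{i+1}$, then $\Omega_\nu\ge\Delta_i$, and the sum of $\theta_\nu$ over these $\nu$ is
$\Obig(\eps\beta_i)$. Hence, with $q_\infty=\infty$,
\begin{equation}\label{eq:thetasum}
\sum_{1<N_\nu\le q_k}\theta_\nu=\Obig(\theta).
\end{equation}

\begin{lemma}\label{lem:KAM}
There is $M=M(r)$ with the following property. Under assumption {\rm(\ref{eq:theta})}, with $1\le k\le\infty$,
there are smooth lifts of circle diffeomorphisms $H_0=\id,H_1,\dots$, defined as long as $N_\nu\le q_k$, such that
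\begin{gather*}
|H_\nu^{-1}F^{(\nu)}H_\nu-R_\alpha|_{N_\nu}=\Obig(\eps N_\nu^{-r}),\\
|\log H_\nu'|_{N_\nu}=\Obig(\theta),\qquad|H_\nu-H_{\nu-1}|_{N_\nu}=\Obig(\theta_\nu/N_\nu).
\end{gather*}
\end{lemma}

\begin{proof}
We choose first $M$, then a constant $A\ge3$, and then $c_0$. In this proof the $\Obig$-constants do not depend on
these choices. We show by induction that $v_\nu=H_\nu^{-1}F^{(\nu)}H_\nu-R_\alpha$ satisfies
$|v_\nu|_{N_\nu}\le A\eps N_\nu^{-r}$ and that $|\log H_\nu'|_{N_\nu}\le1$. This holds for $\nu=0$, because $v_0$
is the mean of $F-R_\alpha$.

Let $N=N_{\nu-1}$, $N'=N_\nu$, $H=H_{\nu-1}$ and $v=v_{\nu-1}$. Let $w$ be the trigonometric polynomial with zero
mean such that
$$
w\circ R_\alpha-w=S_{N'}v-\bar v .
$$
The points $j\alpha$, $0\le j<N'$, are $\Omega_\nu$-separated on the circle, so
$\sum_{0<|j|<N'}{\rm dist}(j\alpha,\Z)^{-2}=\Obig(\Omega_\nu^{-2})$. The Cauchy--Schwarz inequality and Parseval's
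identity give $\|w\|_0=\Obig(\|v\|_0/\Omega_\nu)$. By Bernstein's inequality,
$$
N'|w|_{N'}+|w'|_{N'}=\Obig(\zeta_\nu),\qquad\text{where}\quad\zeta_\nu=AM^r\theta_\nu .
$$
By (\ref{eq:thetasum}), the sum of all $\zeta_\nu$ is as small as we wish. Put $h=\id+w$ and $H_\nu=H\circ h$. For
large $M$, (\ref{eq:add}) gives $|\log H_\nu'|_{N'}=\Obig(\zeta_1+\dots+\zeta_\nu)\le1$, and (\ref{eq:scale}) gives
$|H_\nu-H|_{N'}=\Obig(\zeta_\nu/N')$. These are the last two estimates of the lemma.

Next, $(R_\alpha+v)\circ h=h\circ R_\alpha+E$, where
$$
E=\bar v+\bigl((S_{N'}v)\circ h-S_{N'}v\bigr)+(v-S_{N'}v)\circ h .
$$
Bernstein's inequality and (\ref{eq:smoothing}) give $|E-\bar v|_{N'}=\Obig\bigl((\zeta_\nu+M^{-m})|v|_N\bigr)$.
The map $H_\nu^{-1}FH_\nu$ has rotation number $\alpha$, so it agrees with $R_\alpha$ at some point $x$. There
$$
E(x)=H^{-1}F^{(\nu-1)}H_\nu(x)-H^{-1}FH_\nu(x)=\Obig(\eps N^{-r}).
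$$
Therefore $|E|_{N'}=\Obig\bigl((A\zeta_\nu+AM^{-m}+1)\eps N^{-r}\bigr)$.

By (\ref{eq:scale}), the same bound holds for
$$
H_\nu^{-1}F^{(\nu-1)}H_\nu-R_\alpha=h^{-1}\circ(h\circ R_\alpha+E)-h^{-1}\circ(h\circ R_\alpha).
$$
Since $|F^{(\nu)}-F^{(\nu-1)}|_{N'}=\Obig(\eps N^{-r})$, another application of (\ref{eq:scale}) gives
$$
|v_\nu|_{N'}\le C(A\zeta_\nu+AM^{-m}+1)M^r\,\eps(N')^{-r},\qquad C=C(r).
$$
The induction closes if $CM^{r-m}\le\frac13$, $A\ge3CM^r$, and $c_0$ is so small that $CM^r\zeta_\nu\le\frac13$.
\end{proof}

\begin{lemma}\label{lem:run}
Under assumption {\rm(\ref{eq:theta})}, with $1\le k<\infty$, the diffeomorphism $F$ has an $\eps'$-model of level
$k$, where
$$
\eps'=\eps\Delta_{k-1}^\tau\bigl(1+\Obig(\theta^2+\alpha_{k-1}^\kappa)\bigr).
$$
\end{lemma}

\begin{proof}
Write $q=q_k$, $\Delta=\Delta_{k-1}$, $a=\alpha_{k-1}$ and $\sigma=a^{1/(2r)}$. Then $q\Delta\sim1$ and
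$q_{k-1}\sim aq$. Since $\sigma q\ge aq\ge\frac12$, there is $N=N_\nu\le q$ with $N\sim\sigma q$. Let $H=H_\nu$ be
given by Lemma~\ref{lem:KAM}, and put
$$
G=H^{-1}FH,\qquad V=\frac{(H')^r}{H'\circ R_\alpha}.
$$
The function $H'=1+\Obig(\theta)$ has mean $1$. Hence the mean of $V$ is $1+\Obig(\theta^2)$. Moreover,
$V'=\Obig(N)$. By the Denjoy--Koksma inequality for the rotation, the sum of $q$ consecutive values of $V$ along an
orbit differs from $q\bar V$ by at most the variation of $V$. Thus
\begin{equation}\label{eq:mean}
\sum_{i<q}V(x+i\alpha)=q\bigl(1+\Obig(\theta^2+\sigma)\bigr).
\end{equation}

Magnify all the maps $N$ times, keeping their names, and write $R$ for the magnified rotation. Put
$\eta=\eps N^{1-r}$ and $u=F-F^{(\nu)}$. Now $|\log H'|_1=\Obig(1)$, and by (\ref{eq:smoothing})
\begin{equation}\label{eq:rough}
\|u\|_r=\Obig(\eta),\qquad|\nabla_tu|\le\eta|t|^r+\Obig(\eta|t|^m).
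\end{equation}
By Lemma~\ref{lem:KAM}, $H^{-1}F^{(\nu)}H=R+v$ with $|v|_1=\Obig(\eta)$. Hence
$$
G-R=v+\Phi\cdot u\circ H,\qquad\Phi=\int_0^1(H^{-1})'\bigl(H\circ(R+v)+s\,u\circ H\bigr)\,ds .
$$
The function $(H^{-1})''$ is bounded in $C^{m-1}$, and so in $\Lambda^r$. By (Z2),
$\Phi=1/(H'\circ R)+\Obig(\eta)$ in $\Lambda^r$, and $\|G-R\|_r=\Obig(\eta)$.

The number $q\eta$ is small, because
$$
q\eta\sim\eps\beta_{k-1}(q_{k-1}/N)^{r-1}=\Obig\bigl(\theta(a/\sigma)^{r-1}\bigr)=\Obig(\theta a^{1/2}).
$$
Therefore the identity $G^j-R^j=\sum_{i<j}(G-R)\circ G^i$ and (Z2) give, by induction on $j$,
\begin{equation}\label{eq:iterates}
\|G^j-R^j\|_r=\Obig(j\eta),\qquad j\le q .
\end{equation}
For $i<q$ it follows that $H\circ G^i=H\circ R^i$ and $\Phi\circ G^i=1/(H'\circ R^{i+1})$ up to errors
$\Obig(q\eta)$ in $\Lambda^r$. Apply Lemma~\ref{lem:chain} to the two terms of $(G-R)\circ G^i$, and use
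(\ref{eq:rough}) and $\nabla_tv=\Obig(\eta|t|^m)$. For $t=\Obig(\sigma)$ we get
$$
\bigl|\nabla_t\bigl((G-R)\circ G^i\bigr)(x)\bigr|\le\eta|t|^r\bigl(V(x/N+i\alpha)+\Obig(\sigma^{1/2})\bigr).
$$
Summing over $i<q$ with the help of (\ref{eq:mean}), we obtain
\begin{equation}\label{eq:top}
|\nabla_tG^q|\le q\eta|t|^r\bigl(1+\Obig(\theta^2+\sigma^{1/2})\bigr),\qquad t=\Obig(\sigma).
\end{equation}

Magnify a further $(N\Delta)^{-1}\sim\sigma^{-1}$ times, and choose the orientation $(-1)^k$. The maps
$G^{q_{k-1}}-Np_{k-1}$ and $G^q-Np_k$ become a pair $f,g$. By (\ref{eq:top}), (\ref{eq:iterates}) and
$q\Delta\le1$,
\begin{gather*}
[g]_{r,J_*}\le\eps\Delta^\tau\bigl(1+\Obig(\theta^2+\sigma^{1/2})\bigr),\\
\|f-R_{-1}\|_r=\Obig(q_{k-1}\eta/\sigma)=\Obig(\eps\Delta^\tau a\sigma^{-r})=\Obig(\eps\Delta^\tau a^{1/2}).
\end{gather*}
Lemma~\ref{lem:glue} now gives the required model.
\end{proof}

From now on $c_0$ is fixed so that Lemmas~\ref{lem:KAM} and~\ref{lem:run} hold. We collect the results of this
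subsection in two propositions. The first is the local theorem.

\begin{proposition}\label{prop:local}
Let $F$ have rotation number $\alpha$, and let $[F]_r\le\eps$, where $0<\eps B_\infty(\alpha)\le c_0$. Then the
conjugacy of $F$ is $C^1$. If moreover $\alpha\in D_\delta$ with $\delta<\tau$, then it is of class
$\Lambda^{r-1-\delta}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:KAM} and (\ref{eq:thetasum}), the maps $H_\nu$ converge in $C^1$ to a diffeomorphism $H$, and
$H^{-1}FH=R_\alpha$. If $\alpha\in D_\delta$, then $\Omega_\nu^{-1}\le{\rm const}\cdot N_\nu^{1+\delta}$, so
$|H_\nu-H_{\nu-1}|_{N_\nu}\le{\rm const}\cdot N_\nu^{-(r-1-\delta)}$. By (\ref{eq:lacunary}),
$H\in\Lambda^{r-1-\delta}$. Since $r-1-\delta>1$, the same holds for $H^{-1}$.
\end{proof}

The second proposition describes what happens if the local theorem never becomes applicable. We write
$z_+=\max\{z,0\}$.

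\begin{proposition}\label{prop:escape}
Suppose that $\eps B_\infty(\alpha_n)>c_0$ whenever $T$ has an $\eps$-model of level $n$. Then there are indices
$j_1<j_2<\dots$ and real numbers $d_i$ such that, in the notation
$$
y_i=\tau\log(1/\Delta_{j_i-1}),\qquad x_i=y_i-d_i,\qquad b_i=\log(1/\beta_{j_i}),
$$
we have
\begin{gather}
x_{i+1}\ge(1+\tau/3)\,x_i>0,\label{eq:x}\\
d_{i+1}=d_i+\tau(d_i-b_i)_++C\min\{1,e^{2(d_i-b_i)}\}+\zeta_i,\label{eq:d}\\
e^{d_{i+1}}\sum_{l>j_i}\beta_l>c_0 .\label{eq:tail}
\end{gather}
Here $C=C(r)>0$, $\zeta_i\ge0$ and $\sum\zeta_i<\infty$.
\end{proposition}

\begin{proof}
Let $\eps_1$ be small enough. By Lemma~\ref{lem:start}, $T$ has an $\eps_1$-model of some level $n_1$. Suppose that
we have an $\eps_i$-model of level $n_i$, with $\eps_i\le\eps_1$. Define $d_i$ by
$\eps_i=e^{d_i}\Delta_{n_i-1}^\tau$, and put $\eps(l)=e^{d_i}\Delta_{l-1}^\tau$ for $l\ge n_i$. Then
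$$
\eps_iB_k(\alpha_{n_i})=\sum_{n_i\le l<n_i+k}e^{d_i}\beta_l,\qquad e^{d_i}\beta_l=\frac{\eps(l)}{\alpha_l}.
$$
For $k=\infty$ this sum exceeds $c_0$. The terms with $\alpha_l>\eps(l)^{1/2}$ contribute at most
$\sum\eps(l)^{1/2}=\Obig(\eps_i^{1/2})\le c_0/2$. So there is a first index $j=j_i\ge n_i$ with
$\alpha_j\le\eps(j)^{1/2}$. Put $n_{i+1}=j+1$ and $\omega=\eps(j)/\alpha_j=e^{d_i-b_i}$.

If $\omega\le c_0/2$, Lemma~\ref{lem:run} gives a model of level $j+1$ with seminorm at most
$$
\eps(j+1)\bigl(1+\Obig(\omega^2+\eps_i^{\kappa/2})\bigr).
$$
If $\omega>c_0/2$, Lemma~\ref{lem:run} gives an $\Obig(\eps(j))$-model of level $j$; for $j=n_i$ we have one
already. As $\alpha_j=\Obig(\eps(j))$, Lemma~\ref{lem:small} applies to it. It gives a model of level $j+1$ with
seminorm $\Obig(\eps(j)^{1+\tau})=\Obig(\eps(j+1)\omega^\tau)$.

In both cases we obtain an $\eps_{i+1}$-model of level $n_{i+1}$ with
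$$
\eps_{i+1}=\eps(j+1)\max\{1,\omega\}^\tau\exp\bigl(C\min\{1,\omega^2\}+C\eps_i^{\kappa/2}\bigr),
$$
provided $C$ is large enough. This is (\ref{eq:d}) with $\zeta_i=C\eps_i^{\kappa/2}$. Moreover,
$$
\eps_{i+1}=\Obig\bigl(\eps(j)\max\{\alpha_j,\eps(j)\}^\tau\bigr)=\Obig\bigl(\eps(j)^{1+\tau/2}\bigr),
$$
so $\eps_{i+1}\le\eps(j)^{1+\tau/3}\le\eps_i^{1+\tau/3}$. Hence the construction continues and $\sum\zeta_i<\infty$.
Since $\eps(j)=e^{-x_i}$ and $e^{-x_{i+1}}\le\eps_{i+1}$, we get (\ref{eq:x}). Finally, (\ref{eq:tail}) is the
inequality $\eps_{i+1}B_\infty(\alpha_{n_{i+1}})>c_0$.
\end{proof}

\subsection{Statements that use the arithmetic of $\rho$}

No diffeomorphisms appear in this subsection. Substituting $\mu_n=e^{z_n}\Delta_{n-1}^\tau$ in (\ref{eq:H}), we get
\begin{equation}\label{eq:z}
\mu_n/\alpha_n=e^{z_n}\beta_n,\qquad z_{n+1}=z_n+\tau(z_n+\log\beta_n)_+ .
\end{equation}
The sequence $z_n$ is non-decreasing, and it increases exactly when $\mu_n>\alpha_n$. Thus $\rho\in\Hcal_r$ if and
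only if $\rho\in\Bcal_r$ and, for every $\mu_0\in(0,1)$, the inequality $\mu_n>\alpha_n$ holds only finitely many
times.

The recursion is monotone in its initial value, and $\mu_{n+1}\ge\mu_n^{1+\tau}$. So a solution started at any
index $n$ with $\mu_n<1$ is dominated by one started at the index $0$ with $\mu_0$ close to $1$. Hence for
$\rho\in\Hcal_r$,
\begin{equation}\label{eq:late}
\text{every solution of (\ref{eq:z}) started with }z_n<\tau\log(1/\Delta_{n-1})\text{ is bounded.}
\end{equation}

\begin{lemma}\label{lem:dioph}
If $0\le\delta<\tau$, then $D_\delta\subset\Hcal_r$.
\end{lemma}

\begin{proof}
For $\rho\in D_\delta$ we have $\alpha_n\ge{\rm const}\cdot\Delta_{n-1}^\delta$, so $\sum\beta_n<\infty$. Put
$x_n=\log(1/\mu_n)>0$, $y_n=\tau\log(1/\Delta_{n-1})$ and $a_n=\log(1/\alpha_n)$. Then
$$
x_{n+1}=x_n+\tau\min\{a_n,x_n\},\qquad y_{n+1}=y_n+\tau a_n,
$$
and $a_n\le\vartheta y_n$ for some $\vartheta<1$ and all large $n$. Suppose that $x_n<a_n$ infinitely often. Since
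$y_n-x_n$ is non-decreasing, $x_n<y_n$ for all large $n$. For such $n$ we have $\min\{a_n,x_n\}\ge a_nx_n/y_n$, so
the ratio $x_n/y_n$ does not decrease. Whenever $x_n<a_n$, it is multiplied by at least
$(1+\tau)/(1+\tau\vartheta)>1$. This contradicts $x_n/y_n<1$.
\end{proof}

\begin{remark}
The inclusion $\Hcal_r\subset\Bcal_r$ is strict. Take $k_{n+1}=\lceil q_n^\tau/n^2\rceil$ for $n\ge1$. Then
$\beta_n\sim n^{-2}$, so $\rho\in\Bcal_r$. Start (\ref{eq:z}) at a large $n$ with $z_n=4\log n$. By induction,
$z_l\ge4\log l$ and $z_{l+1}\ge(1+\tau/3)z_l$ for all $l\ge n$. So (\ref{eq:late}) fails.
\end{remark}

The main result of this subsection is that the extra terms in (\ref{eq:d}) are harmless. Here it is essential that
the term $e^{d_i-b_i}$ appears squared.

\begin{proposition}\label{prop:arith}
If $\rho\in\Hcal_r$, then every sequence $d_i$ satisfying {\rm(\ref{eq:x})} and {\rm(\ref{eq:d})} is bounded.
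\end{proposition}

\begin{proof}
The sequence is non-decreasing. Suppose that $d_i\to+\infty$. Since $\sum\beta_n<\infty$, also $b_i\to+\infty$, and
we may assume that all $d_i$ and $b_i$ are positive.

We first show that $\lambda=\liminf d_i/y_i$ is less than $1$. Put $a_i=\log(1/\alpha_{j_i})=y_i-b_i$. Then
$y_{i+1}=y_i+\tau a_i+u_i$ with $u_i\ge0$. As $d_i-b_i=a_i-x_i$, equation (\ref{eq:d}) gives
$$
x_{i+1}=x_i+\tau\min\{a_i,x_i\}+u_i-C_i,
$$
where the $C_i\ge0$ are bounded. Both $a_i$ and $x_i$ lie in $(0,y_i)$, so $x_{i+1}+C_i\ge x_iy_{i+1}/y_i$. In
other words,
$$
\frac{x_{i+1}}{y_{i+1}}\ge\frac{x_i}{y_i}\Bigl(1+\frac{C_i}{x_{i+1}}\Bigr)^{-1}.
$$
By (\ref{eq:x}), $\sum1/x_i<\infty$. Hence $\inf x_i/y_i>0$ and $\lambda<1$.

If $\lambda=0$, put $L=2$ and $L'=3$. Otherwise choose any $1<L<L'<1/\lambda$. Call an index $i$ {\em weak} if
$b_i\ge Ld_i$. For a weak index the term $(d_i-b_i)_+$ vanishes. If $\lambda=0$, a weak index satisfies
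$e^{2(d_i-b_i)}\le e^{-b_i}=\beta_{j_i}$. If $\lambda>0$, it satisfies $e^{2(d_i-b_i)}\le e^{-2(L-1)d_i}$, and $d_i$
grows at least exponentially, since $d_i\ge\lambda x_i/2$ for large $i$. In both cases the sum of $d_{i+1}-d_i$ over
weak indices converges. Put
$$
d_i^*=d_i+\sum_{l\ge i,\ l\text{ weak}}(d_{l+1}-d_l).
$$
Then $d_{i+1}^*=d_i^*$ for weak $i$, and $d_{i+1}^*-d_i^*=\tau(d_i-b_i)_++C_i$ for the other indices.

Since $L'\lambda<1$, there are arbitrarily large $i_0$ with $L'd_{i_0}^*<y_{i_0}$. Start (\ref{eq:z}) at the index
$j_{i_0}$ with the value $L'd_{i_0}^*$. We claim that $z_{j_i}\ge L'd_i^*$ for all $i\ge i_0$. At a weak index this
inequality is preserved, because $z_n$ does not decrease. At any other index $b_i<Ld_i$, and
$$
z_{j_{i+1}}-z_{j_i}\ge\tau(L'd_i-b_i)\ge\tau L'(d_i-b_i)_++\tau(L'-L)\min\{b_i,d_i\}.
$$
The last term exceeds $L'C_i$ if $i_0$ is large. This proves the claim. Thus $z_n$ is unbounded, contrary to
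(\ref{eq:late}).
\end{proof}

\subsection{Proof of Theorem~\ref{th:main} and of sufficiency in Theorem~\ref{th:C1}}

Sufficiency in Theorem~\ref{th:C1}(b) is contained in Proposition~\ref{prop:local}.

Let $T\in\Lambda^r$ and $\rho\in\Hcal_r$. If the hypothesis of Proposition~\ref{prop:escape} held, the sequence
$d_i$ would be bounded by Proposition~\ref{prop:arith}. Then (\ref{eq:tail}) would contradict the convergence of
$\sum\beta_l$. So $T$ has an $\eps$-model $F$ of some level $n$ with $\eps B_\infty(\alpha_n)\le c_0$. By
Proposition~\ref{prop:local} the conjugacy of $F$ is $C^1$, and hence so is that of $T$. This is sufficiency in
Theorem~\ref{th:C1}(a).

If $\rho\in D_\delta$ and $r>2+\delta$, then $\rho\in\Hcal_r$ by Lemma~\ref{lem:dioph}, so such a model exists. Its
rotation number $\alpha_n$ belongs to $D_\delta$, because the condition
$\alpha_l\ge{\rm const}\cdot\Delta_{l-1}^\delta$ is preserved by a shift of the index. By
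Proposition~\ref{prop:local} the conjugacy of $F$ is of class $\Lambda^{r-1-\delta}$, and hence so is that of $T$.
This proves Theorem~\ref{th:main}.\qed

\section{Examples}

\subsection{Proof of Theorem~\ref{th:sharp} and of necessity in Theorem~\ref{th:C1}(b)}

We use successive conjugations, as in~\cite{AK} and~\cite[Chapter~XI]{H}. Choose indices $n_1<n_2<\dots$ such that
the numbers $Q_i=q_{n_i}$ have large enough ratios $Q_{i+1}/Q_i$, and choose $\theta_i\in(0,\frac12]$. Put
$$
w_i(x)=\frac{\theta_i}{2\pi Q_i}\sin2\pi Q_ix,\qquad H_0=\id,\quad H_i=H_{i-1}\circ(\id+w_i),
$$
and $T^{[i]}=H_iR_\rho H_i^{-1}$. Let $\Theta_i=\sum_{l<i}\theta_l$. By (\ref{eq:add}),
$|\log H_i'|_{Q_i}=\Obig(\Theta_{i+1})$. We have
$$
T^{[i]}=H_{i-1}\circ\bigl(R_\rho\circ H_{i-1}^{-1}+(w_i\circ R_\rho-w_i)\circ H_i^{-1}\bigr)
$$
and $|w_i\circ R_\rho-w_i|_{Q_i}=\Obig(\theta_i\Delta_{n_i}/Q_i)$. By (\ref{eq:scale}), there is a non-decreasing
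positive function $C(\cdot)$, depending only on $r$, such that
\begin{equation}\label{eq:AK}
|T^{[i]}-T^{[i-1]}|_{Q_i}\le\eta_iQ_i^{-r},\qquad\eta_i=C(\Theta_i)\,\theta_i/\beta_{n_i}.
\end{equation}

Suppose that all $\eta_i$ are at most a small number $\eta$. By (\ref{eq:lacunary}), the limit $T=\lim T^{[i]}$ is
a diffeomorphism with $\|T-R_\rho\|_r=\Obig(\eta)$. If also $\sum\eta_i<\infty$, the convergence takes place in
$C^r$. Since $\|H_i-H_{i-1}\|_0\le(3/2)^i/Q_i$, the maps $H_i$ converge uniformly to some $H$, and
$T\circ H=H\circ R_\rho$. So $T$ has rotation number $\rho$. The map $\phi\circ H$ commutes with $R_\rho$, and
therefore $H=\phi^{-1}$ up to a rotation.

\medskip
{\em Necessity in Theorem~\ref{th:C1}(b).} Let $\sum\beta_n=\infty$. Take for $n_i$ an arithmetic progression with
a large difference such that $\sum\beta_{n_i}=\infty$. Define recursively
$$
\theta_i=\min\bigl\{\tfrac12,\ \eta\beta_{n_i}/C(\Theta_i)\bigr\}.
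$$
Then $\sum\theta_i=\infty$: otherwise $C(\Theta_i)$ would be bounded, and $\sum\beta_{n_i}$ would converge. All
$H_i$ fix $0$, and $H_i'(0)=\prod_{l\le i}(1+\theta_l)\to\infty$.

From $\|(\log H_i')'\|_0\le\frac32\|(\log H_{i-1}')'\|_0+\Obig(Q_i)$ we get $(\log H_i')'=\Obig(Q_i)$. Also
$H=H_i\circ\hat H_i$, where $\|\hat H_i-\id\|_0\le\sum_{l>i}\|w_l\|_0\le1/(2Q_i)$. Hence
$$
Q_iH(1/Q_i)\ge Q_iH_i\bigl(1/(2Q_i)\bigr)\sim H_i'(0)\to\infty .
$$
So $H$ is not Lipschitz, while $\eta$ can be arbitrarily small.\qed

\medskip
{\em Proof of Theorem~\ref{th:sharp}.} Note that $\beta_nq_n^{s-1}\sim q_{n+1}/q_n^{r-s}$. We take
$\theta_i=\omega_iQ_i^{1-s}$ along a very sparse sequence $n_i$, so that $\sum\theta_i\le\frac12$ and $H_i'\sim1$.
In case (a), let $\omega_i=i$, and choose $n_i$ with $\beta_{n_i}Q_i^{s-1}$ so large that $\eta_i\le2^{-i}\eta$.
Then $T\in C^r$. In case (b), choose $n_i$ with $\beta_{n_i}Q_i^{s-1}$ bounded away from zero, and let $\omega_i$ be
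a small constant. Then $T\in\Lambda^r$.

Let $x=1/(4Q_i)$ and $t=1/(2Q_i)$. The function $H_i-H_{i-1}$ has the sign of $w_i$ and is comparable with it, and
$w_i(x+lt)=(-1)^l\|w_i\|_0$. Therefore
$$
|\nabla_t(H_i-H_{i-1})(x)|\sim\omega_iQ_i^{-s}.
$$
We also have $|\nabla_tH_{i-1}|\le t^m\|H_{i-1}^{(m)}\|_0$ and $\|H-H_i\|_0=\Obig(1/Q_{i+1})$. Both are
$o(Q_i^{-s})$ if the sequence is sparse enough. So $|\nabla_tH(x)|\sim\omega_it^s$ for large $i$.

In case (a) this shows that $H\notin\Lambda^s$. In case (b) it shows that $H\notin C^s$, since the $m$th differences
of a $C^s$ function with integer $s<m$ are $o(t^s)$, uniformly on compact sets.\qed

\subsection{Proof of necessity in Theorem~\ref{th:C1}(a)}

For irrational $\alpha\in(0,1)$ and small $\lambda>0$, let $\Gcal(\alpha,\lambda)$ be the set of circle
diffeomorphisms $G=R_\alpha+\gamma$ with rotation number $\alpha$ such that $\|\gamma\|_r\le\lambda$ and $\gamma=0$
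outside $[\frac14,\frac34]+\Z$. This set is compact in $C^1$. In the next two lemmas the symbols
$q_k,p_k,\Delta_k,\alpha_k$ refer to $\alpha$.

Let $k\ge1$, and let $I=\Delta^{(k-1)}(y_0)$ be a fundamental segment of $R_\alpha$. Identify it with $[-1,0]$ by
$y=y_0+(-1)^k\Delta_{k-1}z$. We call the segments $I+j\alpha$, $0\le j<q_k$, the {\em floors}, and identify them
with $I$ by translation.

\begin{lemma}\label{lem:insert}
Let $G=R_{\alpha_k}+\gamma\in\Gcal(\alpha_k,\lambda)$. Let $\Gamma$ be a circle diffeomorphism that preserves every
floor and is the identity elsewhere. Suppose that its restrictions to the floors, composed in the order of
increasing $j$, give $\id+\gamma$. Then $R_\alpha\circ\Gamma$ has rotation number $\alpha$. Its first-return map to
$[-1,0)\subset I$ is $G\bmod1$, with return times at most $2q_k$.
\end{lemma}

\begin{proof}
After $q_k$ steps a point $z\in[-1,0)$ arrives at $G(z)\in[\alpha_k-1,\alpha_k)$. If $G(z)\ge0$, this point lies in
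$\Delta^{(k)}(y_0)$. It then moves under $R_\alpha$ alone, and reaches $G(z)-1$ after $q_{k-1}$ further steps. Along
an orbit of $G\bmod1$ this second case has frequency $\alpha_k$. So the rotation number equals
$(p_k+\alpha_kp_{k-1})/(q_k+\alpha_kq_{k-1})=\alpha$.
\end{proof}

The following lemma is a converse to Lemmas~\ref{lem:small} and~\ref{lem:run} taken together.

\begin{lemma}\label{lem:reverse}
There is $C_0=C_0(r)$ with the following property. Let $\lambda$ be small enough, $\alpha\le\lambda/4$, $k\ge1$ and
$\ell=\lambda\Delta_{k-1}/\alpha$. Then for every $G\in\Gcal(\alpha_k,\lambda\ell^\tau)$ there is
$F\in\Gcal(\alpha,C_0\lambda)$ such that

{\rm(i)} the first-return map of $F$ to a segment of length $\ell$ in $[\frac14,\frac34]$ is affinely conjugate to
$G\bmod1$ on $[-1,0)$, with return times at most $2q_k$;

{\rm(ii)} $(F^j)'(x)\ge2$ for some $x$ and some $0<j\le1/\alpha$.
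\end{lemma}

\begin{proof}
Note that $\ell\le\lambda$. Fix smooth functions $\chi_1,\chi_2$ from the circle to $[0,1]$, with disjoint supports
in $(0.3,0.7)$, such that $\chi_1=1$ on $J=[0.4,0.5]$ and $\chi_2=1$ on some segment. Consider the vector field
$$
X=\alpha+(\lambda-\alpha)\chi_1-s\alpha\chi_2 .
$$
By the intermediate value theorem, $\int_0^1dx/X=1/\alpha$ for some $s\in(0,1)$. Let $W(y)$ be the image of $0$
under the flow of $X$ at time $y/\alpha$. Then $W$ is a smooth circle diffeomorphism, and the time-one map of $X$ is
$F_*=WR_\alpha W^{-1}$. We have $F_*-R_\alpha=\Obig(\lambda)$ in $C^m$, and $F_*=R_\alpha$ outside
$[\frac14,\frac34]$. On $J$ the map $W^{-1}$ is affine with slope $\alpha/\lambda$.

The segment $W^{-1}J$ has length $\Delta_{k-1}/(10\ell)$. Choose $y_0$ so that it contains $I$. The circle is
partitioned into $q_k$ segments, each made of one floor and at most one shorter segment
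$\Delta^{(k)}(y_0+j\alpha)$. So the number $P$ of floors inside $W^{-1}J$ is at least $1/(20\ell)-2$, and
$1/P=\Obig(\ell)$. Number these floors by $i=1,\dots,P$ in the order of increasing $j$. With
$G=R_{\alpha_k}+\gamma$, define $\Gamma$ on the $i$th of them as
$$
\Bigl(\id+\frac iP\gamma\Bigr)\circ\Bigl(\id+\frac{i-1}P\gamma\Bigr)^{-1}
=\id+\frac1P\,\gamma\circ\Bigl(\id+\frac{i-1}P\gamma\Bigr)^{-1}.
$$
Let $\Gamma$ be the identity elsewhere, and put $F=WR_\alpha\Gamma W^{-1}$. By Lemma~\ref{lem:insert}, $F$ has
rotation number $\alpha$ and satisfies (i).

We have $F=F_*\circ(\id+u)$, where $u=W\Gamma W^{-1}-\id$ is a sum of bumps. Each is supported in the middle half of
a segment of length $\ell$, and these segments do not overlap. Each bump has supremum norm
$\Obig(\ell\|\gamma\|_r/P)=\Obig(\lambda\ell^r)$ and seminorm $\Obig(\ell^{1-r}\|\gamma\|_r/P)=\Obig(\lambda)$. A
difference $\nabla_tu$ with $m|t|<\ell/2$ involves only one bump, and for larger $t$ the supremum bound suffices. So
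$\|u\|_r=\Obig(\lambda)$, and $F\in\Gcal(\alpha,C_0\lambda)$ by (Z2).

Finally, $F(0)=\alpha$. The orbit of $0$ has steps $\Obig(\lambda)$, so it enters $[0.4,0.45]$ during its first
turn, at a time $j\le1/\alpha$. There $F-\id=\lambda+u\ge\lambda/2$. Thus $F^j$ maps $[0,\alpha]$ onto a segment of
length at least $\lambda/2\ge2\alpha$, which gives (ii).
\end{proof}

Now let $\rho\notin\Hcal_r$. By the previous subsection we may assume that $\rho\in\Bcal_r$. Then for some
$\mu_0\in(0,1)$ the inequality $\mu_n>\alpha_n$ holds for infinitely many $n$. List all these indices as
$n_1<n_2<\dots$. By (\ref{eq:H}),
$$
\mu_{n_{i+1}}=\mu_{n_i}^{1+\tau}\bigl(\Delta_{n_{i+1}-1}/\Delta_{n_i}\bigr)^\tau,
$$
and in particular $\mu_{n_i}\to0$. Fix $A\ge4$ with $A^\tau\ge C_0$, and put
$$
\lambda_i=A\mu_{n_i},\qquad\ell_i=\lambda_i\Delta_{n_{i+1}-1}/\Delta_{n_i},\qquad
\Gcal_i=\Gcal(\alpha_{n_i},C_0\lambda_i).
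$$
After discarding finitely many indices, $n_1\ge1$ and all $\lambda_i$ are small enough. We have
$\alpha_{n_i}\le\lambda_i/4$ and $\lambda_i\ell_i^\tau=A^\tau\lambda_{i+1}\ge C_0\lambda_{i+1}$. So
Lemma~\ref{lem:reverse}, with $\alpha=\alpha_{n_i}$ and $k=n_{i+1}-n_i$, turns any map of $\Gcal_{i+1}$ into a map
of $\Gcal_i$.

Start from the rotation in $\Gcal_p$ and apply the lemma $p-1$ times. This gives $G_p\in\Gcal_1$. Let $1<i<p$.
Property (ii) of the map in $\Gcal_i$, carried through the affine identifications (i), yields a point $x$ and an
integer $j>0$ with
\begin{equation}\label{eq:witness}
(G_p^j)'(x)\ge2,\qquad{\rm dist}\bigl(G_p^j(x)-x,\Z\bigr)\le\ell_1\cdots\ell_{i-1}.
\end{equation}
Here $j$ is bounded in terms of $i$, independently of $p$. Hence a $C^1$ limit point $G\in\Gcal_1$ of the maps
$G_p$ has property (\ref{eq:witness}) for every $i>1$.

Apply Lemma~\ref{lem:insert} to $G$ with $\alpha=\rho$ and $k=n_1$, placing the whole perturbation on the floor $I$.
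We obtain a $\Lambda^r$ diffeomorphism $T$ with rotation number $\rho$. It has points $x_i$ and iterates $j_i$ such
that $(T^{j_i})'(x_i)\ge2$, while the distance between $x_i$ and $T^{j_i}(x_i)$ on the circle tends to zero. If the
conjugacy were $C^1$, we would have
$$
(T^{j_i})'(x_i)=\frac{\phi'(x_i)}{\phi'(T^{j_i}(x_i))}\to1 .
$$
This contradiction completes the proof of Theorem~\ref{th:C1}.\qed

\end{document}
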